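# Nearly Optimal Hitting Sets for Width-Four Read-Once Branching Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** An explicit hitting set generator is constructed for ordered read-once branching programs of width four and length $n$. For acceptance threshold $\varepsilon\ge 1/n$, its seed length is $O(\log n\,((\log\log n)^2+\log(1/\varepsilon)))$. For constant or inverse polylogarithmic thresholds, this is optimal up to a factor $O((\log\log n)^2)$. The best unconditional bound in the literature is Nisan's $O(\log^2 n)$. The proof has two parts. First, hitting programs of width $w$ is reduced to fooling programs with $w-2$ states and a rejecting sink. Second, programs with two states and a rejecting sink are fooled with polynomially small error and nearly logarithmic seed length.

## I. Introduction

Read-once branching programs describe how an algorithm with little memory uses its random bits. Nisan [1] constructed a pseudorandom generator for them with seed length $O(\log^2 n)$, whereas a nonconstructive argument gives $O(\log n)$. Closing this gap is a central problem in pseudorandomness. It is not settled by the recently announced proof of $\mathsf L=\mathsf{BPL}$ [2], which does not construct such a generator (see [3]).

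For programs with unrestricted transitions, progress has come one width at a time. Small-bias distributions fool width two, as shown by Saks and Zuckerman (see [4]). For width three, hitting sets with nearly logarithmic seed length were found in [5], [6], and pseudorandom generators in [7]. For width four, Doron and Hoza [8] record that no explicit pseudorandom generator, weighted generator or hitting set generator with seed length $o(\log^2 n)$ is known. They obtain better hitting sets under an unproved assumption about permutation programs.

An *ordered program* of width $w$ and length $n$ consists of state sets $V_0,\dots,V_n$ of size at most $w$, a start state $v_0\in V_0$, a set of accepting states in $V_n$, and maps $\phi_t^0,\phi_t^1:V_{t-1}\to V_t$. These two maps form *layer* $t$. An input $x\in\{0,1\}^n$ determines the *walk*
$$
v_t=\phi_t^{x_t}(v_{t-1}),\qquad 1\le t\le n. \tag{1}
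$$
The program outputs $f(x)=1$ if $v_n$ is accepting, and $f(x)=0$ otherwise. A map from $\{0,1\}^s$ to $\{0,1\}^n$ is an *$\varepsilon$-hitting set generator* for width $w$ if every such program that accepts at least an $\varepsilon$ fraction of all inputs accepts a string in its image. The number $s$ is the *seed length*. The generator is *explicit* if it is computable in time polynomial in $n$ and $s$.

We construct, without any assumption, an explicit $\varepsilon$-hitting set generator for width four with seed length
$$
O\big(\log n\,\big((\log\log n)^2+\log(1/\varepsilon)\big)\big),\qquad 1/n\le\varepsilon\le 1/2. \tag{2}
$$

Under a uniform input, (1) is a time-inhomogeneous Markov chain, and we remove two of its states at each time. The first is a state least likely to lead to acceptance. The second depends on the task. To improve the position of the walk, we stop it at its first visit to a best state. To preserve a good position, we split each failing walk at its last visit to a most probable state. For width four, both tasks involve only two states, and for these we construct a generator with small error.

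Throughout, $n\ge4$ and $\log$ is the logarithm to base two. The letter $U$ denotes a uniform string, and $\mathbb E g$ means $\mathbb E g(U)$. A random string $X$ *$\delta$-fools* $g$ if $|\mathbb E g(X)-\mathbb E g|\le\delta$. A generator does so if its output on a uniform seed does. The operations $\oplus$ and $\wedge$ act coordinatewise.

Section II introduces partial programs and bounds their rejection probability. Section III gives the reduction by two states. Section IV constructs the generator for two states, and Section V deduces (2). Earlier results and the techniques taken from them are discussed in Section VI, and Section VII concludes.

## II. Partial Programs

**Definition 1.** A *partial program* of width $k$ consists of distinct coordinates $i_1,\dots,i_N\in\{1,\dots,n\}$, state sets $W_0,\dots,W_N$ of size at most $k$, a start state in $W_0$, and partial maps $\phi_t^0,\phi_t^1$ from $W_{t-1}$ to $W_t$. Layer $t$ reads the bit $x_{i_t}$. The walk *dies* in layer $t$ if the required transition is undefined. The output is $1$ if the walk survives all layers, and $0$ otherwise. To *delete* a state is to remove it and make all transitions into it undefined.

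Adding an absorbing rejecting state turns a partial program of width $k$ into an ordinary program of width $k+1$, with the same order of variables. These are the sudden-death programs of [6].

**Example 1.** A read-once CNF formula is a partial program of width two. The state records whether the current clause is already satisfied, and the walk dies at the end of an unsatisfied clause. Clauses that are parities may also be included.

The next lemma says that a distribution fooling one width cannot greatly inflate a small rejection probability at the next width.

**Lemma 1.** *Let $k\ge2$, and let $X$ $\delta$-fool all partial programs of width $k-1$. If $g$ is a partial program of width $k$ and $p=\Pr[g(U)=0]<1$, then*
$$
\Pr[g(X)=0]\le \frac{kp}{1-p}+n^2\delta. \tag{3}
$$

*Proof.* Let $\pi_t(v)$ be the probability that the walk on a uniform input is alive and at $v$ at time $t$. Choose $c_t$ maximizing $\pi_t$. Then $c_0$ is the start state, and $\pi_t(c_t)\ge(1-p)/k$ for every $t$.

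For $0\le a<t\le N$, let $e_{a,t}$ indicate the following event: the walk started from $c_a$ at time $a$ avoids $c_j$ at every time $a<j<t$, and dies in layer $t$.

This function is a partial program of width $k-1$ on layers $a+1,\dots,t$. To see this, keep only $c_a$ at time $a$, and delete $c_j$ for $a<j<t$. In layer $t$, send the originally undefined transitions to a single final state, and make all the others undefined.

A dying walk of $g$ has a last time $a$ at which it is at $c_a$. Hence $1-g\le\sum_{a<t}e_{a,t}$ on every input. On a uniform input, the state at time $a$ is independent of $e_{a,t}$, so the same decomposition gives
$$
p=\sum_{a<t}\pi_a(c_a)\,\mathbb E e_{a,t}\ \ge\ \frac{1-p}{k}\sum_{a<t}\mathbb E e_{a,t}. \tag{4}
$$
There are at most $n^2$ pairs $(a,t)$, and $X$ $\delta$-fools each $e_{a,t}$. This proves (3). ∎

## III. Reduction of the Width by Two

**Theorem 1.** *Let $w\ge3$, $0<\varepsilon\le1/2$ and $\delta=\varepsilon/(8n^2)$. Suppose that an explicit generator $G:\{0,1\}^s\to\{0,1\}^n$ $\delta$-fools all partial programs of width $w-2$. Then there is an explicit $\varepsilon$-hitting set generator for ordered programs of width $w$ with seed length*
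$$
O\big(s+w\log(1/\varepsilon)\log(wn/\varepsilon)\big).
$$

The proof uses four lemmas. Fix an ordered program $f$ of width $w$ with $\mathbb E f\ge\varepsilon$. By redirecting the last layer, we may assume that $V_n$ consists of one accepting state and one rejecting state. Let $X$ be the output of $G$ on a uniform seed, and put
$$
k=w-1,\qquad \alpha=\delta/w .
$$

**Definition 2.** Let $a\le b$, $u\in V_a$ and $v\in V_b$. There is a *move* from $(a,u)$ to $(b,v)$ if the bits $X_{a+1},\dots,X_b$ take the walk of $f$ from $u$ to $v$ with probability at least $\alpha$.

Staying at $(a,u)$ is a move. Every single transition is also a move, because a literal is a partial program of width one and $1/2-\delta\ge\alpha$. We shall join the start state to the accepting state by few moves.

Let $q_t(v)$ be the probability of acceptance from $v\in V_t$ on uniform bits. Write $m_t$ and $M_t$ for the minimum and maximum of $q_t$. Each value of $q_{t-1}$ is an average of two values of $q_t$, so
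$$
[m_{t-1},M_{t-1}]\subseteq[m_t,M_t]. \tag{5}
$$
In particular, $M_t\ge\varepsilon$ for all $t$. Also $m_n=0$.

**Lemma 2.** *Two moves lead from $(0,v_0)$ to a pair $(t_0,u_0)$ satisfying*
$$
m_{t_0}\le\varepsilon/2,\qquad q_{t_0}(u_0)-m_{t_0}\ge\varepsilon/(2n).
$$

*Proof.* If $m_0\le\varepsilon/2$, take $(t_0,u_0)=(0,v_0)$. Otherwise, $\min\{m_t,\varepsilon/2\}$ decreases from $\varepsilon/2$ to $0$, so it drops by at least $\varepsilon/(2n)$ at some time $t_0\ge1$. Then $m_{t_0}<\varepsilon/2$ and $m_{t_0-1}-m_{t_0}\ge\varepsilon/(2n)$.

On input $X$, some state at time $t_0-1$ is reached with probability at least $1/w$. This gives the first move. That state has value at least $m_{t_0-1}$, and so does one of its two successors. Take this successor as $u_0$. ∎

For each $t\ge t_0$, delete from $V_t$ one state of value $m_t$. Denote the remaining set by $W_t$, and the resulting partial program on layers $t_0+1,\dots,n$ by $P$. Since $M_t>m_t$, we have $1\le|W_t|\le k$. Moreover, $u_0\in W_{t_0}$, and $W_n$ contains only the accepting state. As long as a walk of $P$ survives, it is a walk of $f$.

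Let $h_t(v)$ be the probability of surviving in $P$ from $(t,v)$ to time $n$, with $h_t=0$ at the deleted state. Choose $\tau_t\in W_t$ maximizing $h_t$, and put $H_t=h_t(\tau_t)$.

**Lemma 3.** *We have $h_{t_0}(u_0)\ge\varepsilon/(2n)$ and*
$$
\varepsilon/2\le H_{t_0}\le H_{t_0+1}\le\dots\le H_n=1 .
$$

*Proof.* We show by backward induction that $h_t\ge q_t-m_t$. This holds at time $n$, and at every deleted state. For $v\in W_t$ with $t<n$, averaging over its two successors gives
$$
h_t(v)\ge q_t(v)-m_{t+1}\ge q_t(v)-m_t,
$$
where the last step uses (5). Both lower bounds now follow from Lemma 2. The sequence $H_t$ is nondecreasing because, on $W_t$, each value of $h_t$ is an average of values of $h_{t+1}$. ∎

**Lemma 4.** *If $a\ge t_0$ and $h_a(u)\ge\varepsilon/(4n)$, then there is a move from $(a,u)$ to $(b,\tau_b)$ for some $b\ge a$.*

*Proof.* We may assume $u\ne\tau_a$. Every surviving walk of $P$ ends at $\tau_n$. Hence there is a time $b>a$ for which the following event has uniform probability at least $\varepsilon/(4n^2)=2\delta$: the walk of $P$ from $(a,u)$ avoids $\tau_t$ for $a<t<b$, and is at $\tau_b$ at time $b$.

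Keep only $u$ at time $a$ and only $\tau_b$ at time $b$, and delete $\tau_t$ in between. This expresses the event as a partial program of width $k-1=w-2$. Its probability under $X$ is therefore at least $\delta\ge\alpha$. ∎

**Lemma 5.** *Put $\eta=1/(8k)$. Let $a\ge t_0$, and let $b\le n$ be the last time with $H_b\le(1+\eta)H_a$. Then there is a move from $(a,\tau_a)$ to a pair $(b,u)$ with $h_b(u)\ge H_a/2$.*

*Proof.* We may assume $b>a$. Let $g$ consist of layers $a+1,\dots,b$ of $P$, started at $\tau_a$, with all final states satisfying $h_b<H_a/2$ deleted. Let $p=\Pr[g(U)=0]$.

The expected value of $h_b$ along the walk of $P$ from $(a,\tau_a)$ is $H_a$, where a dead walk has value zero. Thus
$$
H_a\le(1-p)(1+\eta)H_a+pH_a/2,
$$
which gives $p\le2\eta=1/(4k)\le1/8$. By Lemma 1,
$$
\Pr[g(X)=0]\le\frac{1/4}{7/8}+\frac{\varepsilon}{8}<\frac12 .
$$
Some final state of $g$ is therefore reached under $X$ with probability at least $1/(2k)\ge\alpha$. ∎

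*Proof of Theorem 1.* Begin with the two moves of Lemma 2, and then proceed in stages. Each stage starts at a state whose $h$-value is at least $\varepsilon/(4n)$. For the first stage this holds by Lemma 3.

In a stage, apply Lemma 4 to reach some $(a,\tau_a)$, and then Lemma 5 to reach $(b,u)$ with $h_b(u)\ge H_a/2\ge\varepsilon/4$. If $b=n$, then $u$ is the accepting state and we stop. Otherwise, move to a successor of $u$ whose $h$-value is at least $\varepsilon/4$, and start the next stage there.

In the latter case $H_{b+1}>(1+\eta)H_a$. Since $H_t$ is nondecreasing and lies in $[\varepsilon/2,1]$, there are at most $1+\log(2/\varepsilon)/\log(1+\eta)$ stages. After padding with stationary moves, we obtain a chain of exactly
$$
J=O(w\log(1/\varepsilon))
$$
moves from the start state to the accepting state, where $J$ depends only on $w$ and $\varepsilon$. Let their times be $0=a_0\le a_1\le\dots\le a_J=n$. The set $S_j\subseteq\{0,1\}^s$ of seeds that realize the $j$th move has density at least $\alpha$.

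Put $z=\lceil\log(2J/\alpha)\rceil$. Draw $\psi:\{0,1\}^z\to\{0,1\}^s$ from a pairwise independent family whose members have descriptions of length $O(s+z)$, such as the affine maps with a Toeplitz matrix. By Chebyshev's inequality, the image of $\psi$ misses $S_j$ with probability at most $1/(\alpha2^z)\le1/(2J)$. Hence there are a single $\psi$ and strings $y_1,\dots,y_J$ with $\psi(y_j)\in S_j$ for all $j$.

The hitting set generator reads its seed as a tuple
$$
(\psi;\ a_1,\dots,a_{J-1};\ y_1,\dots,y_J).
$$
On the coordinates in $(a_{j-1},a_j]$, it outputs the corresponding coordinates of $G(\psi(y_j))$. If the times are not nondecreasing elements of $\{0,\dots,n\}$, it outputs $0^n$.

This definition does not depend on $f$. For the tuple found above, the output realizes all $J$ moves in succession, so $f$ accepts it. The seed length is $O(s+J(z+\log n))$, as claimed. ∎

## IV. A Generator for Partial Programs of Width Two

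**Theorem 2.** *For every $0<\delta\le1/2$, there is an explicit generator that $\delta$-fools all partial programs of width two, in any order of the variables, with seed length*
$$
O\big(\log(n/\delta)\cdot\log\log(n/\delta)\cdot\log\log n\big).
$$

### A. Tools and Parameters

Write $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$, $\widehat g(S)=\mathbb E[g\chi_S]$ and $\|g\|=\sum_S|\widehat g(S)|$. This norm is submultiplicative. A conjunction of literals has norm at most one. By Parseval's identity, a $\{0,1\}$-valued function of $d$ affine forms over $\mathbb F_2$ has norm at most $2^{d/2}$.

A random string $D$ is *$\beta$-biased* if $|\mathbb E\chi_S(D)|\le\beta$ for all $S\ne\emptyset$. Such a string $\beta\|g\|$-fools every function $g$. We use two published results.

1. A $\beta$-biased string of length $n$ can be generated explicitly from $O(\log(n/\beta))$ uniform bits [9].
2. There is an absolute constant $C\ge1$ such that every read-once branching program $g$ of width three, reading at most $n$ variables in any fixed order, satisfies [10]
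$$
\sum_{|S|=j}|\widehat g(S)|\le(C\log n)^{3j}\qquad\text{for all }j\ge1. \tag{6}
$$

In particular, (6) holds for partial programs of width two.

Fix an absolute constant $R_*\ge2$ such that, for all $R\ge R_*$ and $\ell=\lceil\frac12\log R\rceil$,
$$
7+4(\ell+1)R^{1/2}+\ell R^{9/10}\le R^{19/20}. \tag{7}
$$
Let $L\ge2\log n$ be an integer, to be chosen later, and put $K=(C\log n)^{6L}$. Let $\beta$ be the largest power of two satisfying
$$
\beta\le\min\{2^{-9L},\ 2^{-2L}K^{-2},\ 2^{-L}(2L)^{-R_*L}\}. \tag{8}
$$
Then $\log(1/\beta)=O(L\log L)$.

For the rest of this section, $g$ is a partial program of width two. By adding unreachable states, we take all its state sets to be $\{0,1\}$. Permuting coordinates preserves bias, so in each proof we name the coordinates so that layer $t$ reads $x_t$. The strings $D$ and $T$ are $\beta$-biased, and $D,T,U$ are independent.

**Definition 3.** A layer is *lossy* if it has an undefined transition. Let $\mu(g)$ be the least number of lossy layers in a width-two partial program computing the same function as $g$. The *restriction* of $g$ by $(D,T)$ is
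$$
g_{D,T}(y)=g\big(D\oplus(T\wedge y)\big).
$$

For fixed $D$ and $T$, the restriction is again a partial program of width two. We show that restriction preserves the mean and reduces $\mu$, and that small bias suffices once $\mu$ is small.

### B. Preservation of the Mean

The following lemma is due to Forbes and Kelley [11]. We include their argument with our parameters.

**Lemma 6.** $\big|\mathbb E\, g(D\oplus(T\wedge U))-\mathbb E g\big|\le5n2^{-L}$.

*Proof.* Let $a_{t,v}$ indicate that the walk is at $v$ at time $t$, and let $b_{t,v}$ indicate survival from $(t,v)$ to the end. Then $g=\sum_va_{t,v}b_{t,v}$ for each $t$. Grouping the sets of size at least $2L$ by their $(2L)$th smallest element gives
$$
g=\mathbb E g+\sum_{0<|S|<2L}\widehat g(S)\chi_S+\sum_{t,v}F_{t,v}\,b_{t,v},
$$
where
$$
F_{t,v}=\sum_{|S|=2L,\ \max S=t}\widehat{a_{t,v}}(S)\chi_S .
$$

Put $Z=D\oplus(T\wedge U)$. This string is $\beta$-biased. By (6) and (8), the terms with $0<|S|<2L$ contribute at most $2LK\beta\le2^{-L}$ to the error.

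Given $D$ and $T$, the factors $F_{t,v}(Z)$ and $b_{t,v}(Z)$ depend on disjoint coordinates of $U$, and the second lies in $[0,1]$. Also,
$$
\mathbb E_UF_{t,v}(Z)=\sum_{|S|=2L,\ \max S=t}\widehat{a_{t,v}}(S)\,\chi_S(D)\,\mathbf 1[T\text{ vanishes on }S].
$$
Consider the second moment of this expression over $(D,T)$. By Parseval's identity, the diagonal terms sum to at most $2^{-2L}+\beta$. By (6), the other terms contribute at most $\beta K^2$. The second moment is thus at most $3\cdot2^{-2L}$.

By the Cauchy–Schwarz inequality, each of the at most $2n$ pairs $(t,v)$ contributes at most $2\cdot2^{-L}$ to the error. ∎

### C. Reduction of the Number of Lossy Layers

**Lemma 7.** *Let $R_*\le R\le n$ and $\mu(g)\le RL$. There is a width-two partial program $g'$, not depending on $(D,T)$, such that:*

*(i) either $g'=g$, or else $g\le g'$ and $\mathbb E g'\le2^{-L}$;*

*(ii) $\Pr[\mu(g'_{D,T})>R^{19/20}L]\le2L\,2^{-L}$.*

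*Proof.* The claim is trivial if $g$ is constant. Otherwise, choose a representation with $\mu(g)$ lossy layers and, subject to this, with as few layers as possible. It has two properties.

(a) In every layer, $\phi_t^0\ne\phi_t^1$. Otherwise the layer could be composed with a neighboring layer, without increasing the number of lossy layers.

(b) Every lossy layer has an undefined transition at a state reachable from the start. Otherwise its missing transitions could be defined arbitrarily, without changing the function.

Put $\ell=\lceil\frac12\log R\rceil$, so that $1\le\ell\le L$. Call a lossy layer $t>\ell$ *exposed* if, from each of the two states at time $t-\ell-1$, some choice of $x_{t-\ell},\dots,x_t$ makes the walk die in one of these layers. Call the other lossy layers $t>\ell$ *shielded*.

*Step 1: Exposed layers.* Put $Q=(\ell+1)2^{\ell+1}L$. If there are at most $Q$ exposed layers, let $g'=g$.

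Otherwise, let $g'$ be the initial part of the program ending with the $Q$th exposed layer. Then $g\le g'$. Some residue class modulo $\ell+1$ contains at least $2^{\ell+1}L$ of these exposed layers, and their windows $\{t-\ell,\dots,t\}$ are disjoint. Whatever the earlier bits are, a walk entering such a window dies in it with probability at least $2^{-\ell-1}$. Therefore
$$
\mathbb E g'\le(1-2^{-\ell-1})^{2^{\ell+1}L}\le2^{-L}.
$$
In both cases (i) holds, and $g'$ has at most $Q$ exposed layers.

*Step 2: Shielded layers.* Let $t$ be a shielded layer of $g'$. There is a state $u$ at time $t-\ell-1$ from which every walk survives through layer $t$. By (b), there is also a walk $d_0,\dots,d_{t-1}$ from the start to a state $d_{t-1}$ at which layer $t$ has an undefined transition.

A walk from $u$ cannot be at $d_j$ at any time $t-\ell-1\le j\le t-1$, since it could then follow the second walk and die. So, on every input, it is at the other state $\bar d_j=1-d_j$. Consequently,
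$$
\phi_j^0(\bar d_{j-1})=\phi_j^1(\bar d_{j-1})=\bar d_j,\qquad t-\ell\le j\le t-1, \tag{9}
$$
and both transitions of layer $t$ are defined at $\bar d_{t-1}$. By (a) and (9), each of these layers $j$ has a bit $b_j$ for which $\phi_j^{b_j}$ does not send $d_{j-1}$ to $d_j$.

Say that $t$ is *cleared* if $T_j=0$ and $D_j=b_j$ for some $t-\ell\le j\le t-1$. In the restricted program, $d_j$ is then unreachable, and by (9) so is $d_{t-1}$. All undefined transitions of cleared layers thus leave unreachable states. Defining them arbitrarily does not change $g'_{D,T}$, and these layers cease to be lossy.

*Step 3: Counting the layers that are not cleared.* Put
$$
\kappa=\lceil5L/\ell\rceil,\qquad y=RL\,2^{-\ell/5},
$$
so that $5L\le\ell\kappa\le6L$. Fix a residue class modulo $\ell$, and let $Y$ count the shielded layers of $g'$ in this class that are not cleared. Within the class, the sets $\{t-\ell,\dots,t-1\}$ are disjoint.

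The event that none of $\kappa$ given shielded layers in the class is cleared depends on $2\ell\kappa$ bits of the $\beta$-biased string $(D,T)$. Its probability is at most
$$
(3/4)^{\ell\kappa}+2^{\ell\kappa}\beta\le2\cdot2^{-2\ell\kappa/5},
$$
since $3/4\le2^{-2/5}$ and $\beta\le2^{-9L}$. Hence
$$
\mathbb E\binom Y\kappa\le\frac{(RL)^\kappa}{\kappa!}\cdot2\cdot2^{-2\ell\kappa/5}.
$$
If $Y\ge y+\kappa$, then $\binom Y\kappa\ge y^\kappa/\kappa!$. Markov's inequality gives
$$
\Pr[Y\ge y+\kappa]\le2\cdot2^{-\ell\kappa/5}\le2\cdot2^{-L}.
$$

Take a union bound over the $\ell\le L$ classes, and count also the first $\ell$ layers and the exposed layers. Except with probability $2L2^{-L}$,
$$
\mu(g'_{D,T})\le\ell+Q+\ell(\kappa+y)\le L\big(7+4(\ell+1)R^{1/2}+\ell R^{9/10}\big).
$$
By (7), this proves (ii). ∎

### D. Programs with Few Lossy Layers

**Lemma 8.** *If $\mu(g)\le R_*L$, then $|\mathbb E g(D)-\mathbb E g|\le5n2^{-L}$.*

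*Proof.* Take a representation with $m\le\min\{n,R_*L\}$ lossy layers. A partial map on $\{0,1\}$ that is not a permutation takes at most one value. Extend each such map $\phi_j^b$ to a constant map, and call $b$ a *reset* of layer $j$.

Let $\sigma_t(x)$ be the state of this completed program at time $t$. It agrees with the original walk as long as that walk survives. Thus
$$
g=\prod_{t\text{ lossy}}e_t,\qquad e_t(x)=\mathbf 1\big[\text{the original }\phi_t^{x_t}\text{ is defined at }\sigma_{t-1}(x)\big].
$$

Fix a lossy layer $t$. List in decreasing order the layers before $t$ that have a reset, and append $0$ to the list. For a listed $j>0$, let $A_j$ indicate that $j$ is the last layer before $t$ in which a reset is read. Let $A_0$ indicate that no reset is read before $t$. These indicators sum to one, and each is a conjunction of literals or a constant.

When $A_j=1$, the state at time $j$ is a function of $x_j$, or is the start state if $j=0$. Each later layer before $t$ adds to the state, modulo two, a function of its own bit. Every function of one bit is affine over $\mathbb F_2$. So $\sigma_{t-1}$ agrees with a fixed affine form on the set $A_j=1$, and there $e_t$ is a function of this form and of $x_t$. It follows that $\|A_je_t\|\le2$.

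Let $e_t'$ be the sum of $A_je_t$ over the first $L$ entries of the list, or over the whole list if it is shorter. Then $\|e'_t\|\le2L$. If $e'_t(x)\ne e_t(x)$, then none of $L$ specified layers, each of which has a reset, reads a reset. This event is empty or is a conjunction of $L$ literals on distinct coordinates. Its probability is at most $2^{-L}+\beta$ under both $U$ and $D$.

The product of the $e'_t$ has norm at most $(2L)^m$. By (8),
$$
|\mathbb E g(D)-\mathbb E g|\le\beta(2L)^m+2m(2^{-L}+\beta)\le5n2^{-L}.
$$
This is the required bound. ∎

### E. The Generator

*Proof of Theorem 2.* Put $R_j=n^{(19/20)^j}$, and let $r\ge0$ be the least index with $R_r\le R_*$. Then $r=O(\log\log n)$. Take independent $\beta$-biased strings $X_r$ and $D_j,T_j$ for $0\le j<r$, and define
$$
X_j=D_j\oplus(T_j\wedge X_{j+1}). \tag{10}
$$
The generator outputs $X_0$.

Let $\gamma_j$ be the largest value of $|\mathbb E g(X_j)-\mathbb E g|$ over the width-two partial programs with $\mu(g)\le R_jL$. Lemma 8 gives $\gamma_r\le5n2^{-L}$.

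Let $j<r$ and $\mu(g)\le R_jL$, and take $g'$ from Lemma 7. Except with probability $2L2^{-L}$, the restriction of $g'$ by $(D_j,T_j)$ is $\gamma_{j+1}$-fooled by the independent string $X_{j+1}$. Together with Lemma 6, this gives
$$
|\mathbb E g'(X_j)-\mathbb E g'|\le\gamma':=\gamma_{j+1}+(2L+5n)2^{-L}.
$$
If $g'=g$, this bounds the error for $g$. Otherwise, Lemma 7(i) shows that $\mathbb E g(X_j)$ and $\mathbb E g$ both lie in $[0,\gamma'+2^{-L}]$. In either case the error is at most $\gamma'+2^{-L}$, and so
$$
\gamma_0\le(r+1)(5n+2L+1)2^{-L}.
$$

Every width-two partial program has $\mu(g)\le n\le R_0L$. A suitable $L=O(\log(n/\delta))$ makes $\gamma_0\le\delta$. Each of the $2r+1$ biased strings needs $O(L\log L)$ uniform bits, which gives the stated seed length. ∎

## V. Hitting Sets for Width Four

**Theorem 3.** *For $1/n\le\varepsilon\le1/2$, there is an explicit $\varepsilon$-hitting set generator for ordered read-once branching programs of width four and length $n$ with seed length*
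$$
O\big(\log n\,\big((\log\log n)^2+\log(1/\varepsilon)\big)\big).
$$

*Proof.* With $\delta=\varepsilon/(8n^2)$, Theorem 2 gives a generator with seed length $s=O(\log n\,(\log\log n)^2)$. Apply Theorem 1 with $w=4$. ∎

**Corollary 1.** *For each constant $c>0$, there is an explicit set of $n^{O((\log\log n)^2)}$ strings that contains an accepted input of every ordered width-four program with acceptance probability at least $(\log n)^{-c}$.*

**Remark 1.** Seed length at least $\log n$ is necessary, even for $\varepsilon=1/2$. Indeed, given fewer than $n$ strings, some nonzero linear form over $\mathbb F_2$ vanishes on all of them. This form is a width-two program with acceptance probability $1/2$. In the range of Corollary 1, the seed length of Theorem 3 is therefore optimal up to a factor $O((\log\log n)^2)$.

## VI. Relationship to Previous Work

### A. Hitting Sets for Small Width

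The closest work is that of Doron and Hoza [8]. Let $1\le c<2$. They assume explicit generators for width-six permutation programs with error $1/n$ and seed length $\widetilde O(\log^c n)$. From this they derive hitting set generators for width four with threshold $1/\operatorname{polylog} n$ and seed length $\widetilde O(\log^c n)$. Theorem 3 gives the strongest case $c=1$ of their conclusion without the assumption.

The plan of obtaining hitting sets from a low-error generator of smaller width, at an additional cost of $O(\log n\log(1/\varepsilon))$ bits, is theirs. Their reduction lowers the width by one, and so calls for a low-error generator for all programs of width three. Theorem 1 requires only programs with two states and a sink. This excludes programs that permute three states, and permutation programs are the reason for the assumption in [8].

Deleting a worst state at each time goes back to the reduction to sudden-death programs in [6]. Cutting a walk where its acceptance probability has grown, and serving all pieces from one shared seed, is the method of Hoza and Zuckerman [12]. The pairwise independent sampling is that of Chor and Goldreich [13].

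### B. Generators from Iterated Restrictions

The recursion (10) and Lemma 6 come from [11], within the framework of [14], [6]. Stopping after about $\log\log n$ rounds, once the function has simplified, appears in [6], [7], [15], [16]. Meka, Reingold and Tal [7] measure progress by counting colliding layers, and shorten a program when it has too many parts. Lemma 7 adapts both ideas to lossy layers. The description of a two-state walk by its last reset, used in Lemma 8, is the standard one for width two [4].

Seed length $\widetilde O(\log(n/\delta))$ was known for read-once CNF formulas with parity clauses [6], for locally monotone programs of width three [7], and for monotone programs of constant width [16]. Theorem 2 allows parity layers, resets and rejections to be interleaved arbitrarily, as the reduction in Section III requires.

### C. Products of Stochastic Matrices

Inclusion (5) is the one-dimensional case of the nesting of convex hulls under stochastic matrices; see Bolouki and Malhamé [17, Lemma 4]. Inequality (4) uses the comparison in [17, Lemma 1] between transition weights and probability flows, which holds when state probabilities are bounded below. A general program has no such bound at all states. We apply the comparison only along a sequence of most probable states, and treat each fatal excursion from that sequence as one transition.

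## VII. Conclusion

We obtained explicit hitting sets for ordered read-once branching programs of width four, with nearly optimal seed length at constant and inverse polylogarithmic thresholds. Two states are removed by a decomposition of the walk, and the remaining two are handled by pseudorandom restrictions.

The construction is one-sided and does not give a pseudorandom generator for width four. For polynomially small thresholds, (2) is still of order $\log^2 n$. By Theorem 1, an analogue of Theorem 2 for partial programs of width three would extend the result to width five.

## References

[1] N. Nisan, "Pseudorandom generators for space-bounded computation," *Combinatorica*, vol. 12, 1992.

[2] OpenAI, "Exact derandomization of logarithmic space: L = RL = BPL," preprint, 2026.

[3] G. Cohen, D. Doron, and N. Goldgraber, "A forward-backward weight analysis of INW for permutation branching programs," arXiv:2607.18168, 2026.

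[4] A. Bogdanov, Z. Dvir, E. Verbin, and A. Yehudayoff, "Pseudorandomness for width-2 branching programs," *Theory of Computing*, vol. 9, 2013.

[5] J. Šíma and S. Žák, "Almost $k$-wise independent sets establish hitting sets for width-3 1-branching programs," in *Proc. CSR*, 2011.

[6] P. Gopalan, R. Meka, O. Reingold, L. Trevisan, and S. Vadhan, "Better pseudorandom generators from milder pseudorandom restrictions," in *Proc. FOCS*, 2012.

[7] R. Meka, O. Reingold, and A. Tal, "Pseudorandom generators for width-3 branching programs," in *Proc. STOC*, 2019.

[8] D. Doron and W. M. Hoza, "Implications of better PRGs for permutation branching programs," in *Proc. APPROX/RANDOM*, LIPIcs, vol. 353, art. 28, 2025.

[9] J. Naor and M. Naor, "Small-bias probability spaces: Efficient constructions and applications," *SIAM J. Comput.*, vol. 22, 1993.

[10] E. Chattopadhyay, P. Hatami, O. Reingold, and A. Tal, "Improved pseudorandomness for unordered branching programs through local monotonicity," in *Proc. STOC*, 2018.

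[11] M. A. Forbes and Z. Kelley, "Pseudorandom generators for read-once branching programs, in any order," in *Proc. FOCS*, 2018.

[12] W. M. Hoza and D. Zuckerman, "Simple optimal hitting sets for small-success RL," *SIAM J. Comput.*, vol. 49, 2020.

[13] B. Chor and O. Goldreich, "On the power of two-point based sampling," *J. Complexity*, vol. 5, 1989.

[14] M. Ajtai and A. Wigderson, "Deterministic simulation of probabilistic constant depth circuits," in *Proc. FOCS*, 1985.

[15] D. Doron, P. Hatami, and W. M. Hoza, "Near-optimal pseudorandom generators for constant-depth read-once formulas," in *Proc. CCC*, 2019.

[16] D. Doron, R. Meka, O. Reingold, A. Tal, and S. Vadhan, "Pseudorandom generators for read-once monotone branching programs," in *Proc. APPROX/RANDOM*, 2021.

[17] S. Bolouki and R. P. Malhamé, "Consensus algorithms and the decomposition-separation theorem," arXiv:1303.6674, 2013.
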